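\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage{a4}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{corollary}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{remarks}[prop]{Remarks}

\newcommand{\G}{\Gamma}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ktop}{K^{\mathrm{top}}}
\DeclareMathOperator{\dist}{dist}
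\DeclareMathOperator{\Prob}{Prob}

\begin{document}

\title[Baum--Connes in positive characteristic]{The Baum--Connes conjecture for torsion-free linear groups in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Baum--Connes conjecture, and with it the Kadison--Kaplansky conjecture, for all countable torsion-free subgroups of $\GL_n(\K)$, where $n$ is arbitrary and $\K$ is any field of positive characteristic. The main step shows that a finitely generated subgroup of $\GL_n(\K)$ has the rapid decay property exactly when its finite subgroups have uniformly polynomial growth in its word metric.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\G$ be a countable group. According to the Baum--Connes conjecture \cite{BCH}, the $K$-theory of its reduced $C^*$-algebra should be computed by the assembly map
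$$
\mu:\Ktop_*(\G)\longrightarrow K_*(C^*_r\G),
$$
which is expected to be bijective. If $\G$ is torsion-free and $\mu$ is onto, then the canonical trace takes integer values on $K_0(C^*_r\G)$, so that $0$ and $1$ are the only idempotents of $C^*_r\G$. This last assertion is the Kadison--Kaplansky conjecture. Accounts of both conjectures can be found in \cite{Va,GJV}.

Counterexamples to both have recently been constructed \cite{OA1,OA2}, and the question is now for which classes of groups they hold. Linear groups are a basic test. Guentner, Higson and Weinberger \cite{GHW} proved that $\mu$ is injective for all countable subgroups of $\GL_n(\K)$, over any field $\K$. For $n=2$ they also obtained surjectivity, from the theorem of Higson and Kasparov \cite{HK}. For $n\geq3$ that approach is ruled out by property (T).

Lafforgue's Banach $KK$-theory \cite{La} overcomes property (T) for groups with the rapid decay property which act properly on suitable nonpositively curved spaces of bounded geometry. With the estimate of \cite{RRS}, this covers cocompact lattices in $\SL_3$ over a non-archimedean local field. Ma, Tiwari and Yu \cite{MTY} have recently reached cocompact lattices of any rank in reductive groups over local fields, by proving a subexponential version of rapid decay. A general linear group need not be a lattice, and its field of definition may have any transcendence degree.

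\bigskip
This paper settles the case of torsion-free groups in positive characteristic. In fact only $p$-torsion has to be excluded.

\bigskip
\noindent\textbf{Theorem \ref{thm:main}.} \emph{Let $\K$ be a field of characteristic $p>0$. Every countable subgroup $\G$ of $\GL_n(\K)$ with no element of order $p$ satisfies the Baum--Connes conjecture. If $\G$ is torsion-free, then $C^*_r\G$ has no idempotent other than $0$ and $1$.}

\bigskip
We prove a more precise result. Suppose that $\G\subset\GL_n(\K)$ is finitely generated, let $B_R$ be its word ball of radius $R$, and put
\begin{equation}\label{eq:Phi}
\Phi(R)=\max\{\,\#(H\cap B_R)\ :\ H\subset\G\ \text{a finite subgroup}\,\}.
\end{equation}

\begin{itemize}
\item We bound the norms of convolution operators in terms of $\Phi$ (Theorem \ref{thm:decay}). In particular $\G$ has rapid decay if and only if $\Phi$ is bounded by a polynomial.
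\item We show that $\mu$ is bijective as soon as $\Phi(R)=e^{o(R)}$ (Theorem \ref{thm:BC}).
\end{itemize}

\medskip
For the first point, we let $\G$ act on the lattices associated with finitely many discrete valuations. To a path $(x_0,\dots,x_s)$ in $\G$ we attach the sum $x_0\Lambda+\dots+x_s\Lambda$, where $\Lambda$ is the standard lattice. Let $T$ be the convolution by a nonnegative function. An idea of Ma, Tiwari and Yu \cite[Lemma 2.2]{MTY} is that, if $T^s$ is expanded as a sum over paths, then prescribing an equivariant label of the path saves one factor $\|T\|$. Their labels are iterated midpoints in a cocompact CAT(0) space, and they have to count the possible sequences of labels. Here the buildings are in general not even locally finite. We show instead that, for a length $s$ depending only on $\G$, \emph{a single lattice} accounts for the norm of $T^s$ up to a polynomial factor (Proposition \ref{prop:select}). Nothing has to be counted, and the residue fields play no role.

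For the second point, the lack of local finiteness prevents a direct appeal to Lafforgue's isomorphism theorem. We use specialisations of the field to construct an amenable $\G$-space $Z$ which is an infinite product of spaces of measures on flag varieties over \emph{local} fields (Proposition \ref{prop:amenable}). As in Higson's proof of injectivity \cite{Hi}, we get a commutative diagram
\begin{equation}\label{eq:diagram}
\vcenter{\xymatrix{
\Ktop_*(\G)\ar[r]^-{\mu}\ar[d]_{\cong}& K_*(C^*_r\G)\ar[d]^{\iota_*}\\
\Ktop_*(\G;C(Z))\ar[r]^-{\cong}& K_*(C(Z)\rtimes_r\G).
}}
\end{equation}
An element of $\ker\iota_*$ already dies on a finite subproduct of $Z$. Only finitely many local fields are then involved, and Lafforgue's homotopy for their $\gamma$-elements shows that the element is zero.

\medskip
The method does not give the conjecture for all linear groups. It leaves open groups with exponentially large unipotent subgroups, and it gives no result in characteristic zero or with coefficients. These limits are discussed in Section \ref{sec:limits}.

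\bigskip
\textbf{On the terminology.} From Section \ref{sec:lattices} on, a \emph{lattice} is a module over a valuation ring, or a finite family of such modules. A finitely generated group has \emph{rapid decay} \cite{Jo} if $\|\lambda(f)\|\leq CR^a\|f\|_2$ for some constants $C,a$, all $R\geq1$ and all $f$ supported in $B_R$.

\bigskip
\textbf{Notation.} We write $\lambda$ for the left regular representation, $|g|$ for the word length, and $\Prob(Y)$ for the probability measures on $Y$. Discrete valuations are normalised to have value group $\Z$.

\section{Valuations and lattices}\label{sec:lattices}

We collect here the algebraic facts used later. The use of valuations to study linear groups follows \cite{GHW}.

\subsection{Finitely generated linear groups}\label{sec:setup}
Until the end of Section \ref{sec:comparison}, $\G$ is a finitely generated linear group over a field of characteristic $p>0$.

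The field generated by the matrix entries of $\G$ embeds in a finite extension of a field $E=\F_p(X_1,\dots,X_k)$ with $k\geq1$. We restrict scalars to $E$ and apply $g\mapsto\operatorname{diag}(g,\det g^{-1})$. After changing $n$, we may thus assume that
$$
\G\subset \SL_n(A),\qquad A=\F_p[X_1,\dots,X_k,h^{-1}],
$$
where $h$ is a nonzero squarefree polynomial. Let $\delta$ be its total degree.

Let $v_1,\dots,v_m$ be the following valuations of $E$: minus the total degree, and the order along each irreducible factor of $h$. For $r\in\N$ put
$$
A_r=\{u\in A:\ v_j(u)\geq -r\ \text{ for all }j\}.
$$
Then
\begin{equation}\label{eq:Ar}
u\in A_r\iff h^ru\ \text{ is a polynomial of degree at most } r(\delta+1).
\end{equation}
Hence the $A_r$ are \emph{finite} sets, and their union is $A$. We fix a finite symmetric generating set $S$ of $\G$ and an integer $c\geq1$ such that the elements of $S$ have their entries in $A_c$.

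\subsection{Lattices}\label{sec:lat}
Let $(k_w)_{w\in\Sigma}$ be a finite family of discretely valued fields, with valuation rings $\cO_w$ and uniformisers $\pi_w$. Put $\cO=\prod_w\cO_w$, $\pi=(\pi_w)_w$ and $V=\bigoplus_w k_w^n$. A \emph{lattice} is a submodule $M=\bigoplus_wM_w$ of $V$, where $M_w$ is the $\cO_w$-span of a basis of $k_w^n$. A finite sum of lattices is a lattice. The standard lattice is $\Lambda=\bigoplus_w\cO_w^n$. The formula
$$
\dist(M,M')=\min\{r\in\N:\ \pi^rM\subset M'\subset\pi^{-r}M\}
$$
defines a metric which is invariant under $\prod_w\GL_n(k_w)$. We have $\dist(\Lambda,g\Lambda)\leq r$ if and only if all entries of all $g_w^{\pm1}$ have valuation at least $-r$.

In the rest of this section and in Section \ref{sec:decay}, the family is $(E,v_j)_{1\leq j\leq m}$ and $\G$ acts diagonally on $V$.

\begin{lemma}\label{lem:stab}
For $x,y\in\G$ we have $\dist(x\Lambda,y\Lambda)\leq c\,|x^{-1}y|$. The stabiliser in $\G$ of any lattice is finite.
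\end{lemma}

\begin{proof}
The first assertion follows from the triangle inequality. If $gN=N$, then $\dist(\Lambda,g\Lambda)\leq r$ with $r=2\dist(\Lambda,N)$, so the entries of $g$ lie in the finite set $A_r$.
\end{proof}

\subsection{The integers $b_i$}
Put $d=nm$ and list the standard basis vectors of the $m$ summands of $V$ as $e_0,\dots,e_{d-1}$. Let $V_i$ be the span of $e_i,\dots,e_{d-1}$, so that $V=V_0\supset\dots\supset V_d=0$. For $0\leq i<d$ and $t\in\Z$ put
$$
I_{i,t}=\pi^{-t}\cO e_i+V_{i+1}\subset V_i .
$$
If $M$ is a lattice, the image of $M\cap V_i$ in $V_i/V_{i+1}$ is a nonzero fractional ideal. There is therefore a unique integer $b_i(M)$ with
$$
(M\cap V_i)+V_{i+1}=I_{i,b_i(M)} .
$$
Thus $b_i(M)\leq t$ means that $M\cap V_i\subset I_{i,t}$. The function $b_i$ is nondecreasing for inclusion, and $b_i(\pi^{-r}M)=b_i(M)+r$. In particular
\begin{equation}\label{eq:blip}
|b_i(M)-b_i(M')|\leq\dist(M,M').
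\end{equation}

\begin{lemma}\label{lem:sum}
Let $M,M'$ be lattices with $M+V_i=M'+V_i$, and let $t\in\Z$.
\begin{enumerate}
\item We have $b_i(M+M')\leq t$ if and only if $b_i(M)\leq t$, $b_i(M')\leq t$ and $M+I_{i,t}=M'+I_{i,t}$.
\item If $b_i(M+M')=t$, then $M+M'+V_{i+1}=M+I_{i,t}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Assume $b_i(M+M')\leq t$. The two inequalities follow by monotonicity. For $u\in M$ there is $u'\in M'$ with $u-u'\in V_i$, and then $u-u'\in(M+M')\cap V_i\subset I_{i,t}$. So $M\subset M'+I_{i,t}$, and we conclude by symmetry. Conversely, under the three conditions,
$$
(M+M')\cap V_i\subset (M+I_{i,t})\cap V_i=(M\cap V_i)+I_{i,t}=I_{i,t}.
$$

(2) The left hand side contains $M$ and $I_{i,t}$. It is contained in the right hand side by (1).
\end{proof}

\section{Paths and rapid decay}\label{sec:decay}

Fix an integer $R\geq1$ and a nonzero function $f\geq0$ supported in $B_R$, with $f(g^{-1})=f(g)$. Let $T$ be the operator on $\ell^2\G$ with matrix $T(x,y)=f(x^{-1}y)$. It is self-adjoint and unitarily equivalent to $\lambda(f)$.

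\subsection{Sets of paths}

\begin{definition}
A \emph{path} of length $s$ from $x_0$ to $x_s$ is a sequence $\omega=(x_0,\dots,x_s)$ in $\G$ whose \emph{weight} $f(\omega)=\prod_{j=1}^sf(x_{j-1}^{-1}x_j)$ is nonzero. The \emph{lattice generated by $\omega$} is
$$
M(\omega)=x_0\Lambda+\dots+x_s\Lambda .
$$
For a set $\cP$ of paths of length $s$, we let $T_\cP(x,y)$ be the sum of the weights of the paths of $\cP$ from $x$ to $y$. We call $\cP$ \emph{symmetric} if it is stable under reversal of paths.
\end{definition}

The matrix $T_\cP$ has nonnegative entries, dominated by those of $T^s$, and its norm increases with $\cP$. It is self-adjoint when $\cP$ is symmetric.

\begin{lemma}\label{lem:split}
Let $\cP$ be a finite symmetric set of paths of length $s$, and put $\theta=\|T_\cP\|$. Let $\cP^1,\dots,\cP^l$ be disjoint symmetric subsets of $\cP$, and suppose that $\|T_{\cP^a}\|\leq\theta'$ for all $a$, where $\theta'\geq0$. Let $\cQ$ be the set of concatenations $\omega\omega'$ of two paths of $\cP$ which do not belong to the same $\cP^a$. Then $\cQ$ is symmetric and
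$$
\|T_\cQ\|\geq \tfrac12\,\theta(\theta-\theta').
$$
\end{lemma}

\begin{proof}
Symmetry is clear. Writing $T_a=T_{\cP^a}$, we have $T_\cQ=T_\cP^2-\sum_aT_a^2$. We may assume $\theta>0$ and $l\geq1$. By the Perron--Frobenius theorem there is a unit vector $\xi\geq0$ with $T_\cP\xi=\theta\xi$. Put
$$
\varepsilon=\langle T_\cQ\xi,\xi\rangle=\theta^2-\sum_a\|T_a\xi\|^2 .
$$
For each $x$ choose an index $a(x)$ maximising $(T_a\xi)(x)$. As $\sum_a(T_a\xi)(x)\leq\theta\xi(x)$, we have $\sum_a(T_a\xi)(x)^2\leq\theta\,\xi(x)\,(T_{a(x)}\xi)(x)$. Summing over $x$ gives
\begin{equation}\label{eq:major}
\sum_x\xi(x)\,(T_{a(x)}\xi)(x)\geq\theta-\varepsilon/\theta .
\end{equation}

Give a path $\omega\in\cP$ from $x$ to $y$ the mass $\xi(x)f(\omega)\xi(y)$. The total mass is $\theta$. By \eqref{eq:major}, the paths with $\omega\in\cP^{a(x)}$ have mass at least $\theta-\varepsilon/\theta$. By reversal, so do the paths with $\omega\in\cP^{a(y)}$. The paths with both properties thus have mass at least $\theta-2\varepsilon/\theta$.

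For these paths $a(x)=a(y)$, since the $\cP^a$ are disjoint. If $\xi_a$ is the restriction of $\xi$ to $\{x:a(x)=a\}$, their mass is therefore
$$
\sum_a\langle T_a\xi_a,\xi_a\rangle\leq\theta'\sum_a\|\xi_a\|^2=\theta' .
$$
Hence $\|T_\cQ\|\geq\varepsilon\geq\theta(\theta-\theta')/2$.
\end{proof}

\subsection{Selecting one lattice}
We first confine the integers $b_i$, by a standard norm localisation argument (cf.\ \cite{CTWY}). Put $L=2dcR$.

\begin{lemma}\label{lem:loc}
There are a finite set $W\subset\G$ and integers $t_0,\dots,t_{d-1}$ such that $\|1_WT1_W\|\geq\|T\|/4$ and $t_i\leq b_i(x\Lambda)<t_i+L$ for all $x\in W$ and all $i$.
\end{lemma}

\begin{proof}
Choose a finitely supported unit vector $\xi\geq0$ with $\langle T\xi,\xi\rangle\geq\|T\|/2$. Tile $\Z^d$ by cubes of side $L$, shift the tiling uniformly at random, and pull it back by $x\mapsto(b_i(x\Lambda))_i$ to a partition $(W_j)$ of the support of $\xi$. If $T(x,y)\neq0$, then by \eqref{eq:blip} and Lemma \ref{lem:stab} the points $x$ and $y$ are separated with probability at most $dcR/L=1/2$. So for some shift
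$$
\sum_j\langle T1_{W_j}\xi,1_{W_j}\xi\rangle\geq\frac{\|T\|}4=\frac{\|T\|}4\sum_j\|1_{W_j}\xi\|^2,
$$
and one of the $W_j$ is as required.
\end{proof}

From now on $s=2^d$ and $J=L+scR+1$.

\begin{prop}\label{prop:select}
There are a lattice $N$ and a set $\cP$ of paths of length $s$, all of which generate $N$, such that
$$
\|T_\cP\|\geq\Big(\frac{\|T\|}{8J^2}\Big)^{s}.
$$
\end{prop}

\begin{proof}
For $i=0,\dots,d$ we construct a finite symmetric set $\cP_i$ of paths of length $2^i$, with vertices in $W$, such that
\begin{equation}\label{eq:ind}
M(\omega)+V_i\ \text{ does not depend on }\omega\in\cP_i,
\end{equation}
and such that the numbers $\theta_i=\|T_{\cP_i}\|$ satisfy
\begin{equation}\label{eq:rec}
\theta_0\geq\|T\|/4,\qquad \theta_{i+1}\geq\theta_i^2/(2J^2).
\end{equation}
This proves the proposition, with $\cP=\cP_d$. Indeed $V_d=0$, and \eqref{eq:rec} gives $\theta_d/(2J^2)\geq(\theta_0/(2J^2))^{s}$.

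Let $\cP_0$ consist of all paths of length $1$ in $W$. Suppose that $\cP_i$ has been constructed, with $i<d$. For $t\in\Z$, partition the paths $\omega\in\cP_i$ satisfying $b_i(M(\omega))\leq t$ according to the value of $M(\omega)+I_{i,t}$, and call the parts \emph{$t$-classes}. They are symmetric. By \eqref{eq:ind} and Lemma \ref{lem:sum}(1), for $\omega,\omega'\in\cP_i$,
\begin{equation}\label{eq:class}
\omega,\omega'\ \text{ lie in a common $t$-class}\iff b_i\big(M(\omega)+M(\omega')\big)\leq t .
\end{equation}
In particular each $(t-1)$-class is contained in a $t$-class. Let $\theta(t)$ be the largest value of $\|T_{\mathcal C}\|$ for a $t$-class $\mathcal C$, with $\theta(t)=0$ if there is none. We know two values of this function.

\begin{itemize}
\item We have $\theta(t_i-1)=0$, because $b_i(M(\omega))\geq b_i(x\Lambda)\geq t_i$ for any vertex $x$ of $\omega$.
\item We have $\theta(t_i-1+J)=\theta_i$. Indeed, if $\omega$ and $\omega'$ have a common endpoint $x$, then $M(\omega)+M(\omega')\subset\pi^{-scR}x\Lambda$, so that $b_i(M(\omega)+M(\omega'))\leq t_i+L+scR=t_i-1+J$. By \eqref{eq:class}, the $(t_i-1+J)$-classes cover $\cP_i$ and have pairwise disjoint sets of endpoints. So $T_{\cP_i}$ is the direct sum of their matrices.
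\end{itemize}

There is therefore an integer $t$ with
$$
\theta(t)\geq\theta(t)-\theta(t-1)\geq\theta_i/J .
$$
Choose a $t$-class $\mathcal C$ with $\|T_{\mathcal C}\|=\theta(t)$. Let $\cP_{i+1}$ be the set of concatenations $\omega\omega'$, where $\omega,\omega'\in\mathcal C$ do not lie in a common $(t-1)$-class. Lemma \ref{lem:split}, applied to $\mathcal C$ and to the $(t-1)$-classes it contains, shows that $\cP_{i+1}$ is symmetric and gives \eqref{eq:rec}.

For $\omega\omega'\in\cP_{i+1}$ we have $b_i(M(\omega)+M(\omega'))=t$ by \eqref{eq:class}. Lemma \ref{lem:sum}(2) then yields
$$
M(\omega\omega')+V_{i+1}=M(\omega)+M(\omega')+V_{i+1}=M(\omega)+I_{i,t}.
$$
The last module depends only on $\mathcal C$, so \eqref{eq:ind} holds for $i+1$.
\end{proof}

\subsection{The paths which generate a given lattice}
The next lemma is the argument of \cite[Lemma 2.2]{MTY}, modified to allow stabilisers.

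\begin{lemma}\label{lem:label}
Let $N$ be a lattice and $\cP$ the set of all paths of length $s$ which generate $N$. Then
$$
\|T_\cP\|\leq\Phi(2sR)^{1/2}\,\|T\|^{s-1}\|f\|_2 .
$$
\end{lemma}

\begin{proof}
Let $H$ be the stabiliser of $N$, which is finite, and let $X\subset\G$ be a set of representatives of the cosets $Hx$. Left translation of paths preserves weights, and $M(g\omega)=gM(\omega)$. So $T_\cP(gx,gy)=T_\cP(x,y)$ for $g\in H$. Moreover, if $\omega$ starts at the unit $e$, there is at most one $x\in X$ with $x\omega\in\cP$. Hence $\sum_{x\in X}T_\cP(x,xg)\leq T^s(e,g)$ for all $g\in\G$, and
\begin{equation}\label{eq:HS}
\sum_{x\in X}\sum_{y\in\G}T_\cP(x,y)^2\leq\sum_{g\in\G}T^s(e,g)^2=\|T^s\delta_e\|^2\leq\|T\|^{2s-2}\|f\|_2^2 .
\end{equation}

Let $x,y\in X$. In the block of $T_\cP$ indexed by $Hx\times Hy$, every row and every column has the sum $\sigma(x,y)=\sum_{g\in H}T_\cP(x,gy)$. That block has norm at most $\sigma(x,y)$, and therefore $\|T_\cP\|^2\leq\sum_{x,y\in X}\sigma(x,y)^2$.

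If $g$ and $g'$ give nonzero terms of $\sigma(x,y)$, then
$$
x^{-1}g'g^{-1}x=(x^{-1}g'y)(x^{-1}gy)^{-1}\in x^{-1}Hx\cap B_{2sR}.
$$
So there are at most $\Phi(2sR)$ nonzero terms, and $\sigma(x,y)^2\leq\Phi(2sR)\sum_{g\in H}T_\cP(x,gy)^2$. We conclude by \eqref{eq:HS}.
\end{proof}

\subsection{The convolution inequality}

\begin{theorem}\label{thm:decay}
Let $\G$ be a finitely generated linear group in positive characteristic. There are constants $C$ and $s$ such that, for every integer $R\geq1$ and every $f:\G\to\C$ supported in $B_R$,
$$
\|\lambda(f)\|\leq C\,R^{2s}\,\Phi(2sR)^{1/2}\,\|f\|_2 .
$$
The group $\G$ has rapid decay if and only if $\Phi$ is bounded by a polynomial.
\end{theorem}

\begin{proof}
Replacing $f$ by $g\mapsto|f(g)|+|f(g^{-1})|$ does not decrease $\|\lambda(f)\|$ and at most doubles $\|f\|_2$. So we may assume that $f$ is as at the beginning of this section. Proposition \ref{prop:select} and Lemma \ref{lem:label} give
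$$
\|T\|^s\leq(8J^2)^s\,\Phi(2sR)^{1/2}\,\|T\|^{s-1}\|f\|_2 .
$$
Since $J\leq(2dc+sc+1)R$, the inequality follows, and with it the ``if'' part.

Conversely, let $H$ be a finite subgroup and $f$ the indicator function of $H\cap B_R$. Testing on the constant function on $H$ shows that $\|\lambda(f)\|\geq\#(H\cap B_R)=\|f\|_2^2$. Rapid decay thus bounds $\Phi(R)^{1/2}$ by a polynomial.
\end{proof}

\section{Action of $\G$ on flag varieties}\label{sec:flags}

For a non-archimedean local field $k'$, let $\cF(k')$ be the compact space of complete flags $F=(F_1\subset\dots\subset F_n)$ in $k'^n$, and put $Z(k')=\Prob(\cF(k'))$. In this section we build an amenable $\G$-space out of such spaces. No assumption is made on $\Phi$.

\subsection{Specialisation}

\begin{lemma}\label{lem:spec}
Let $\mathcal E\subset A$ be finite and let $r'\in\N$. There are a finite field $\F_q$, a ring morphism $\varphi:A\to\F_q(z)$ and a set $\Sigma$ of at most $\delta+1$ discrete valuations of $\F_q(z)$ such that:
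\begin{enumerate}
\item $w(\varphi(u))\geq-c(\delta+1)$ for all $u\in A_c$ and $w\in\Sigma$;
\item if $u\in\mathcal E$ and $w(\varphi(u))\geq-r'$ for all $w\in\Sigma$, then $u\in A_{r'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $0\notin\mathcal E$. Write $h^{r'}u=Q_u/h^l$ for $u\in\mathcal E$, with polynomials $Q_u$ and a common $l\in\N$. For $a,b\in\overline{\F}_p^{\,k}$, consider the restriction to a line, $\varphi_{a,b}(Q)=Q(a+zb)$. Let $U$ be the nonempty Zariski open set of pairs $(a,b)$ such that the leading homogeneous parts of $h$ and of all $Q_u$ are nonzero at $b$. On $U$, the map $\varphi_{a,b}$ preserves the degrees of these polynomials.

Suppose that $h^l$ does not divide $Q_u$. The coefficients of the remainder of $\varphi_{a,b}(Q_u)$ modulo $\varphi_{a,b}(h^l)$ are regular functions on $U$, and we claim that they are not all zero. Fix $b$ occurring in $U$, and choose linear coordinates in which $b$ is the last basis vector. Up to a scalar, $h^l$ is then monic of degree $l\delta$ in the last variable. Euclidean division of $Q_u$ in that variable leaves a remainder $Q'\neq0$. The remainder on the line is $Q'(a+zb)$, which is nonzero for some $a$. This proves the claim.

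As $U$ is irreducible, we can choose $(a,b)\in U$ such that $\varphi=\varphi_{a,b}$ has the following property for all $u\in\mathcal E$: if $\varphi(h^l)$ divides $\varphi(Q_u)$, then $h^l$ divides $Q_u$. Let $\F_q$ contain the coordinates of $a$ and $b$ and the roots of $\varphi(h)$. Then $\varphi$ extends to a morphism $A\to\F_q(z)$. Let $\Sigma$ consist of $-\deg$ and the orders at the roots of $\varphi(h)$.

Assertion (1) follows from \eqref{eq:Ar}, since $\varphi(h)$ has degree $\delta$. Under the hypothesis of (2), $\varphi(Q_u)/\varphi(h^l)$ has no finite pole and has degree at most $r'(\delta+1)$. By the choice of $\varphi$, the fraction $Q_u/h^l$ is a polynomial of the same degree, and $u\in A_{r'}$ by \eqref{eq:Ar}.
\end{proof}

\subsection{Sectors}
We use the usual averages over sectors of a building (cf.\ \cite{Le}). We give the details because the estimate has to be independent of the fields.

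Let $(k_w)_{w\in\Sigma}$ be a finite family of non-archimedean local fields. Put $G=\prod_w\SL_n(k_w)$ and $\cF=\prod_w\cF(k_w)$, and consider lattices for this family as in Section \ref{sec:lat}.

\begin{lemma}\label{lem:sector}
Let $r\geq1$ and $L\geq2r$ be integers. To each $F\in\cF$ and each lattice $M$ one can assign a probability measure $\nu(F,M)$ on the lattices at distance at most $2nL$ from $M$, in such a way that:
\begin{enumerate}
\item $\nu(gF,gM)=g\,\nu(F,M)$ for $g\in G$;
\item $F\mapsto\nu(F,M)$ is locally constant;
\item $\|\nu(F,M)-\nu(F,M')\|_1\leq2nr\,\#\Sigma/L$ whenever $\dist(M,M')\leq r$.
\end{enumerate}
\end{lemma}

\begin{proof}
By taking product measures, we reduce to a single field. For $a\in\Z^n$ put $M[F,a]=\sum_i\pi^{-a_i}(M\cap F_i)$. Let $\nu(F,M)$ be the image under $a\mapsto M[F,a]$ of the uniform measure on the box
$$
D=\{a\in\Z^n:\ 2(n-i)L\leq a_i<2(n-i)L+L\ \text{ for all }i\}.
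$$
The support condition and (1) are clear. The subgroup fixing every lattice within $2nL$ of $M$ is open, so it has open orbits in $\cF$. Hence (2) follows from (1).

For (3), choose bases $(\epsilon_i)$ of $M$ and $(\epsilon'_i)$ of $M'$ whose first $i$ vectors span $F_i$ for each $i$. If $a$ is nonincreasing, $M[F,a]$ has the basis $(\pi^{-a_i}\epsilon_i)$, and likewise for $M'$. Write $\epsilon_i'=\sum_{j\leq i}u_{ji}\epsilon_j$. The entries of the triangular matrix $(u_{ji})$ and of its inverse have valuation at least $-r$. In particular, if $-\kappa_i$ is the valuation of $u_{ii}$, then $|\kappa_i|\leq r$.

Let $a\in D$. For $j<i$ we have $a_j-a_i>2r$, so $a+\kappa$ is decreasing. The coefficient of $\pi^{-a_i}\epsilon_i'$ on $\pi^{-a_j-\kappa_j}\epsilon_j$ is a unit for $j=i$, and has valuation at least $a_j-a_i-2r>0$ for $j<i$. Thus $M'[F,a]=M[F,a+\kappa]$. The uniform measures on $D$ and $D+\kappa$ are at $\ell^1$-distance at most $2nr/L$, which gives (3).
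\end{proof}

\subsection{An amenable space}

\begin{prop}\label{prop:amenable}
There are non-archimedean local fields $k_1,k_2,\dots$ and morphisms $\rho_j:\G\to\SL_n(k_j)$ such that the diagonal action of $\G$ on $Z=\prod_{j\geq1}Z(k_j)$ is amenable.
\end{prop}

\begin{proof}
Put $r=c(\delta+1)$. Fix an integer $L\geq2r$ and put $r'=4nL+2r$. Since $A_{r'}$ is finite, there is an integer $R$ such that every element of $\G$ with entries in $A_{r'}$ has length less than $R$. Apply Lemma \ref{lem:spec} to $r'$ and to the set of entries of the elements of length $R$. Let $k_w$ be the completion of $\F_q(z)$ at $w\in\Sigma$. Through $\varphi$, the group $\G$ acts on $\cF$ and on the lattices for the family $(k_w)$. By the two assertions of that lemma,
\begin{equation}\label{eq:locproper}
\dist(\Lambda,g\Lambda)\leq r\quad\text{if }g\in S,\qquad\qquad \dist(\Lambda,g\Lambda)>r'\quad\text{if }|g|=R .
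\end{equation}

Consider the graph whose vertices are the pairs $(x,M)$, where $x\in\G$ and $M$ is a lattice with $\dist(x\Lambda,M)\leq2nL+r$. Two vertices $(x,M)$ and $(xg,M)$ are joined when $g\in S$. The group $\G$ acts diagonally on this graph.

Two vertices $(x,M)$ and $(y,M)$ satisfy $\dist(\Lambda,x^{-1}y\Lambda)\leq r'$, so $|x^{-1}y|\neq R$ by \eqref{eq:locproper}. As the word length changes by at most one along an edge, every vertex $(y,M)$ in the component of $(x,M)$ has $|x^{-1}y|<R$. Let $\chi(x,M)\in\Prob(\G)$ be the uniform measure on the finite set of these $y$. The map $\chi$ is equivariant and constant on components.

For $F\in\cF$ put
$$
\eta_L(F)=\sum_M\nu(F,\Lambda)(M)\,\chi(e,M)\in\Prob(B_R).
$$
This is a locally constant function of $F$. Let $g\in S$. If $M$ is in the support of $\nu(gF,g\Lambda)$, then $(g,M)$ and $(e,M)$ are vertices in the same component. Hence
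$$
g\,\eta_L(F)=\sum_M\nu(gF,g\Lambda)(M)\,\chi(g,M)=\sum_M\nu(gF,g\Lambda)(M)\,\chi(e,M),
$$
and Lemma \ref{lem:sector}(3) gives
\begin{equation}\label{eq:almost}
\|g\,\eta_L(F)-\eta_L(gF)\|_1\leq 2nr(\delta+1)/L .
\end{equation}
Integrating against product measures, we obtain a continuous map $\prod_{w\in\Sigma}Z(k_w)\to\Prob(B_R)$ which satisfies the same inequality.

Finally let $k_1,k_2,\dots$ list the fields obtained for all values of $L$. The right hand side of \eqref{eq:almost} tends to $0$ as $L\to\infty$, so the action on $Z$ is amenable.
\end{proof}

\section{Comparison between $K_*(C^*_r\G)$ and $K_*(C(Z)\rtimes_r\G)$}\label{sec:comparison}

\subsection{Results used}
We write $j_r$ for Kasparov's reduced descent. The following three results are taken from the literature. In the first two, $G=\SL_n(k')$ for a non-archimedean local field $k'$. This group acts properly on its Bruhat--Tits building.

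\medskip
\noindent\textbf{(A)} (Kasparov and Skandalis \cite{KS}; see also \cite[\S4.4]{GJV}.) The element $\gamma\in KK^G(\C,\C)$ is a product $\beta\otimes_\cB\alpha$, where $\cB$ is a (graded) proper $G$-algebra, $\beta\in KK^G(\C,\cB)$ and $\alpha\in KK^G(\cB,\C)$.

\medskip
\noindent\textbf{(B)} (Lafforgue \cite[Ch.~2]{La}.) There is a length function $\ell$ on $G$ such that, for every $\varepsilon>0$, the elements $\gamma$ and $1$ have the same image in $KK^{\mathrm{ban}}_{G,\varepsilon\ell+C}(\C,\C)$ for some constant $C\geq0$.

\medskip
Let $\cA$ be the completion of $\C\G$ for the norm $\|\lambda(|f|)\|$. It is an unconditional completion in the sense of \cite{La}, and it maps contractively to $C^*_r\G$. For a length function $\ell$ on $\G$, not necessarily proper, let $\cA_\ell$ be the completion for the norm $\|\lambda(e^{\ell}|f|)\|$. Adding a constant to $\ell$ does not change this algebra.

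\medskip
\noindent\textbf{(C)} (Lafforgue \cite[Ch.~1]{La}.) Each element of $KK^{\mathrm{ban}}_{\G,\ell}(\C,\C)$ induces by descent a map $K_*(\cA_\ell)\to K_*(\cA)$. If the element is the image of $y\in KK^\G(\C,\C)$, the canonical maps to $K_*(C^*_r\G)$ intertwine this map with the action of $j_r(y)$.

\subsection{Action of the $\gamma$-elements}
In this subsection $\rho:\G\to G=\SL_n(k')$ is an arbitrary morphism. It need not be injective, nor have discrete image. The spectral radius argument in the next proof is that of \cite[Theorem 1.6]{MTY}.

\begin{lemma}\label{lem:gamma}
If $\Phi(R)=e^{o(R)}$, then $j_r(\rho^*\gamma)$ acts as the identity on $K_*(C^*_r\G)$.
\end{lemma}

\begin{proof}
Let $\ell$ denote the pull-back to $\G$ of the length function in (B). Let $a$ be a square matrix over $\C\G$, supported in $B_R$, and let $\ell_0$ be the maximum of $\ell$ on $B_R$. Each entry $u$ of $a^j$ is supported in $B_{jR}$ and satisfies $\|u\|_2\leq\|\lambda(a)\|^j$. By Theorem \ref{thm:decay},
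$$
\|\lambda(e^{\varepsilon\ell}|u|)\|\leq e^{\varepsilon\ell_0j+o(j)}\,\|\lambda(a)\|^j\qquad(j\to\infty).
$$
So the spectral radius of $a$, as a matrix over $\cA_{\varepsilon\ell}$, is at most $e^{\varepsilon\ell_0}\|\lambda(a)\|$.

It follows that each $x\in K_*(C^*_r\G)$ comes from $K_*(\cA_{\varepsilon\ell})$ for some $\varepsilon>0$:

\begin{itemize}
\item The class of a projection is the class of the spectral projection, for the interval $(1/2,\infty)$, of a self-adjoint matrix $q$ over $\C\G$ with $\|\lambda(q^2-q)\|<1/8$. For small $\varepsilon$, the spectral radius of $q^2-q$ over $\cA_{\varepsilon\ell}$ is less than $1/4$. The spectrum of $q$ then misses the line $\operatorname{Re}z=1/2$, and the Riesz idempotent is the required lift.
\item A class in $K_1$ is represented by a matrix $a$ over $\C\G$ with $\|\lambda(1-a^*a)\|<1/2$ and $\|\lambda(1-aa^*)\|<1/2$. For small $\varepsilon$, both $a^*a$ and $aa^*$ are invertible over $\cA_{\varepsilon\ell}$, and so is $a$.
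\end{itemize}

Pulling back the homotopy of (B) along $\rho$, we see that $\rho^*\gamma$ and $1$ have the same image in $KK^{\mathrm{ban}}_{\G,\varepsilon\ell+C}(\C,\C)$. By (C), $x\otimes j_r(\rho^*\gamma)=x\otimes j_r(1)=x$.
\end{proof}

\begin{lemma}\label{lem:factor}
Let $\iota:\C\to C(Z(k'))$ be the unital inclusion. There is an element $\zeta\in KK^G(C(Z(k')),\C)$ with $\iota^*\zeta=\gamma$.
\end{lemma}

\begin{proof}
Let $Y$ be a proper $G$-space over which the algebra $\cB$ of (A) is defined. Take a continuous cut-off function $\psi\geq0$ on $Y$, so that $\int_G\psi(g^{-1}y)\,dg=1$, and a point $z_0\in Z(k')$. As $G$ acts affinely on the compact convex set $Z(k')$, the formula $y\mapsto\int_G\psi(g^{-1}y)\,gz_0\,dg$ defines a continuous equivariant map $Y\to Z(k')$.

This map makes $C(Z(k'))$ act unitally on $\cB$ by central multipliers. We get an equivariant morphism $\Psi:C(Z(k'))\otimes\cB\to\cB$ with $\Psi(1\otimes b)=b$. Then
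$$
\zeta=(1_{C(Z(k'))}\otimes\beta)\otimes_{C(Z(k'))\otimes\cB}[\Psi]\otimes_\cB\alpha
$$
satisfies $\iota^*\zeta=\beta\otimes_\cB\alpha=\gamma$.
\end{proof}

\subsection{The assembly map}

\begin{theorem}\label{thm:BC}
Let $\G$ be a finitely generated linear group in positive characteristic. If $\Phi(R)=e^{o(R)}$, then $\mu:\Ktop_*(\G)\to K_*(C^*_r\G)$ is an isomorphism.
\end{theorem}

\begin{proof}
Let $Z$ be the space of Proposition \ref{prop:amenable}, and consider the diagram \eqref{eq:diagram} induced by $\iota:\C\to C(Z)$. The space $Z$ is compact and metrisable and the action is amenable, so the bottom arrow is bijective by Tu's theorem \cite{Tu}. As $Z$ is convex and the action is affine, $Z$ is equivariantly contractible for every finite subgroup of $\G$. The left arrow is therefore bijective, as in \cite[\S3]{Hi}. Thus $\iota_*\circ\mu$ is bijective, and it suffices to show that $\iota_*$ is injective.

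Let $x\in\ker\iota_*$, and put $Z_l=\prod_{j\leq l}Z(k_j)$. The algebra $C(Z)\rtimes_r\G$ is the closure of the increasing union of the $C(Z_l)\rtimes_r\G$. Hence $(\iota_l)_*x=0$ for some $l$, where $\iota_l:\C\to C(Z_l)$ is the unital inclusion.

Let $\gamma_j$ and $\zeta_j$ be the elements associated with $k_j$ in Lemma \ref{lem:factor}. Let $\zeta\in KK^\G(C(Z_l),\C)$ be the exterior product of the $\rho_j^*\zeta_j$ for $j\leq l$. Then $\iota_l^*\zeta$ is the product of the $\rho_j^*\gamma_j$. By Lemma \ref{lem:gamma},
$$
x=x\otimes j_r(\rho_1^*\gamma_1)\otimes\dots\otimes j_r(\rho_l^*\gamma_l)=x\otimes j_r(\iota_l^*\zeta)=\big((\iota_l)_*x\big)\otimes j_r(\zeta)=0 .
$$
\end{proof}

\section{Relation with the Kadison--Kaplansky conjecture}\label{sec:KK}

We now drop finite generation. We first recall why the absence of $p$-torsion makes $\Phi$ bounded.

\begin{lemma}\label{lem:bounded}
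Let $\G$ be a finitely generated linear group in characteristic $p>0$ with no element of order $p$. The finite subgroups of $\G$ have bounded order.
\end{lemma}

\begin{proof}
Embed $\G$ in $\SL_n(A)$ as in Section \ref{sec:setup}, and let $\mathfrak m$ be a maximal ideal of $A$. The field $A/\mathfrak m$ is finite, so the kernel $\G_0$ of reduction modulo $\mathfrak m$ has finite index in $\G$. The image of $\G_0$ in each $\SL_n(A/\mathfrak m^j)$ is a $p$-group, and $\bigcap_j\mathfrak m^j=0$. Every torsion element of $\G_0$ thus has $p$-power order, so it is trivial. Finite subgroups of $\G$ therefore embed in $\G/\G_0$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $\K$ be a field of characteristic $p>0$. Every countable subgroup $\G$ of $\GL_n(\K)$ with no element of order $p$ satisfies the Baum--Connes conjecture. If $\G$ is torsion-free, then $C^*_r\G$ has no idempotent other than $0$ and $1$.
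\end{theorem}

\begin{proof}
By Lemma \ref{lem:bounded} and Theorem \ref{thm:BC}, the conjecture holds for every finitely generated subgroup of $\G$. It passes to increasing unions \cite{BMP}, so it holds for $\G$.

If $\G$ is torsion-free, Atiyah's $L^2$-index theorem shows that the canonical trace is integral on the image of $\mu$ in degree $0$ (see \cite{Va}), hence on all of $K_0(C^*_r\G)$. A projection of $C^*_r\G$ then has trace $0$ or $1$, and it equals $0$ or $1$ because the trace is faithful. Every idempotent is similar to a projection.
\end{proof}

\begin{corollary}
The Baum--Connes conjecture holds for:
\begin{enumerate}
\item every countable torsion-free subgroup of $\GL_n(B)$, where $B$ is any commutative unital $\F_p$-algebra;
\item every countable subgroup of the multiplicative group of a division algebra of characteristic $p$ which has finite dimension over its centre.
\end{enumerate}
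The finitely generated groups of either kind have rapid decay.
\end{corollary}

\begin{proof}
We may assume that the group is finitely generated. By Theorem \ref{thm:main}, Lemma \ref{lem:bounded} and Theorem \ref{thm:decay}, it is enough to check that it is linear over a field of characteristic $p$ and has no element of order $p$.

(1) We may assume that $B$ is finitely generated. The kernel of the reduction of $\GL_n(B)$ modulo the nilradical is a torsion group, so we may also assume that $B$ is reduced. Then $B$ embeds in a finite product of fields of characteristic $p$. These fields embed in a common field, and we use block diagonal matrices.

(2) The group is linear over the centre, and $g^p=1$ implies $(g-1)^p=0$, that is $g=1$.
\end{proof}

\section{Unipotent subgroups and the limits of the method}\label{sec:limits}

The hypothesis on $\Phi$ was used only in Lemma \ref{lem:gamma}, through the convolution inequality. It cannot be weakened at that point: by the last paragraph of the proof of Theorem \ref{thm:decay}, a bound $\|\lambda(f)\|\leq e^{o(R)}\|f\|_2$ on $B_R$ forces $\Phi(R)=e^{o(R)}$.

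\begin{remarks}\
\begin{enumerate}
\item The hypothesis fails for $\SL_3(\F_p[X,X^{-1}])$. Let $g=\operatorname{diag}(X,1,X^{-1})$, and let $e_{12}(u)$ denote an elementary matrix. Then $g\,e_{12}(u)\,g^{-1}=e_{12}(Xu)$. By Horner's rule, the $p^R$ matrices $e_{12}(u)$, with $u$ a polynomial of degree less than $R$, have word length $O(R)$. They form a finite subgroup, so $\Phi$ grows exponentially. We obtain no information on the surjectivity of $\mu$ for this group.

\item Positive characteristic is what makes the sets $A_r$, and hence the stabilisers of lattices, finite. In characteristic zero, discrete valuations do not suffice for this. Moreover a torsion-free group may then contain exponentially distorted unipotent subgroups. The case of torsion-free subgroups of $\SL_n(\Z)$ is not settled here.

\item Section \ref{sec:flags} and Lemma \ref{lem:factor} involve no convolution estimate. Theorem \ref{thm:decay}, however, concerns scalar-valued functions, and so the proof of Lemma \ref{lem:gamma} does not extend to crossed products. We make no claim about the conjecture with coefficients.
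\end{enumerate}
\end{remarks}

\end{document}
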